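\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title[Complete ionization for defocusing NLS]{Complete ionization for defocusing nonlinear Schr\"odinger equations with a switched potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing nonlinear Schr\"odinger equation on the line with a compactly supported, time-dependent potential. Suppose that the potential alternates between two different smooth wells or, more generally, that its analytic dependence on time is repeatedly broken by a term $\eta(t)\beta(x)$. We prove that every $H^1$ solution of the septic equation has bounded energy and scatters to a free wave. The wells and the data may be arbitrarily large, and the switching may have any nonzero strength and any period. For higher odd powers the same holds for all bounded solutions. It also holds for a generic smooth time-periodic potential. Thus the weakly localized part of the solution vanishes for all of these equations. The main step is a Liouville theorem: a nonzero solution cannot pass through a single switch without radiating.
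\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the behavior as $t\to\infty$ of large solutions to
\begin{equation}\label{NLS}
i\partial_tu=-\partial_x^2u+V(x,t)u+|u|^{p-1}u,\qquad x\in\R,
\end{equation}
where $V$ is real and localized in space. Asymptotic completeness asks for a list of everything that such a solution can do. When $V$ is large and depends on time, energy is not conserved, spectral theory is unavailable, and the Morawetz inequality has no sign near the origin.

Soffer and Stewart \cite{SS} obtained a general decomposition in this setting. For $p>5$, and under the hypothesis
\begin{equation}\label{bdd}
\sup_{t\ge0}\|u(t)\|_{H^1}<\infty,
\end{equation}
they showed that $u(t)=e^{it\Delta}u_++u_{\rm loc}(t)$. The mass of the weakly localized part $u_{\rm loc}$ lies in $|x|\le t^{1/2+}$, and its kinetic energy lies in $|x|\le t^{1/3+}$. Their theorem leaves two questions open. What is $u_{\rm loc}$? And when does \eqref{bdd} hold for a potential that is driven forever?

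A static well supports standing waves \cite{RW}, so $u_{\rm loc}$ need not vanish. A well that is shaken persistently is expected to lose its contents to radiation, a phenomenon called \emph{complete ionization}. We prove complete ionization, together with \eqref{bdd}, for an explicit class of driven wells and for generic time-periodic ones. There is no smallness, repulsivity or spectral hypothesis.

\subsection{Related work}

\subsubsection{Linear equations with driven potentials}
For time-periodic potentials, Yajima \cite{Ya} and Howland \cite{Ho} proved that solutions split into Floquet bound states and radiation. Dispersive estimates are known under spectral assumptions on the Floquet operator \cite{GJY,Go}. It is harder to decide whether bound states are present. Soffer and Weinstein \cite{SW} proved ionization for weak forcing under a Fermi golden rule. Forcing of arbitrary strength has been treated for a $\delta$ well \cite{CCLR,RL}, and for harmonic forcing of a Coulomb system \cite{CLT}. These proofs rely on the Laplace transform and on linearity. It is also shown in \cite{CCLR} that some analytic forcings do leave a bound state.

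\subsubsection{Nonlinear equations with large data}
Scattering is known for static repulsive potentials \cite{La}, and in models where damping compensates for trapping \cite{LS}. Without such assumptions, the available theorems isolate a free wave and localize the remainder, but do not identify it. See \cite{T04,T08,SWu} for radial solutions in higher dimensions, \cite{StS} for linear equations on the line, and \cite{Jia,HJW} for recent results in space-time cones. Sigal \cite{Si} proved that a given periodic solution is destroyed by generic perturbations. To our knowledge, no previous result gives scattering of all large solutions of \eqref{NLS} for a persistently driven well with bound states.

\subsection{Main results}

Let $\cV$ be the class of real potentials on $\R^2$ that vanish for $|x|\ge1$ and are smooth, with every derivative bounded, outside a uniformly separated set of times. Any other compact support reduces to this one by scaling. If $V\in\cV$ and $s_n\to\infty$, then by the Arzel\`a--Ascoli theorem a subsequence of $V(x,t+s_n)$ converges in $L^1_{\rm loc}$ to an element of $\cV$. We call such elements the \emph{limits} of $V$.

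\begin{defn}
A potential $V\in\cV$ has a \emph{break} at $t_*$ if there are smooth functions $V^\pm(x,t)$, defined for $t$ near $t_*$, such that:
\begin{enumerate}
\item $V=V^+$ just after $t_*$, and $V=V^-$ just before $t_*$;
\item $V^\pm$ are analytic in time: $\|\partial_t^nV^\pm\|_{L^\infty_tC^1_x}\le C^{n+1}n!$;
\item $V^+-V^-=\eta(t)\beta(x)$, where neither factor vanishes identically.
\end{enumerate}
\end{defn}

\begin{thm}\label{main}
Let $p\ge7$ be an odd integer, let $V\in\cV$, and suppose that every limit of $V$ has a break. Let $u$ solve \eqref{NLS} with $u(0)\in H^1$. If $p>7$, assume also that $u$ is bounded on $\R\times[0,\infty)$. Then \eqref{bdd} holds,
\begin{equation}\label{decay}
\int_0^\infty\Big(\|u(t)\|_{H^1(-2,2)}^2+\|u(t)\|_{L^\infty}^6\Big)\,dt<\infty,
\end{equation}
and there is $u_+\in H^1$ such that
\begin{equation}\label{scat}
\lim_{t\to\infty}\|u(t)-e^{it\Delta}u_+\|_{H^1}=0.
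\end{equation}
\end{thm}

For $p=7$ this covers every finite energy solution. For $p>7$ the extra hypothesis is implied by \eqref{bdd}. Two families of examples are the following.
\begin{enumerate}
\item[(a)] $V$ alternates between \emph{any} two distinct functions in $C_c^\infty(-1,1)$, and the time spent in each is bounded above and below. The switching need not be periodic.
\item[(b)] $V=V_0(x)+\eta(t)\beta(x)$, where $V_0,\beta\in C_c^\infty(-1,1)$, $\beta\ne0$, and $\eta$ is periodic and piecewise analytic, but not analytic. Square, triangular and rectified sine waves of any amplitude and frequency are included.
\end{enumerate}
In both cases $V(\cdot,t)$ may have many bound states at every time.

The underlying estimate is stable under perturbation, and this yields a result for smooth driving.

\begin{thm}\label{generic}
Fix an odd $p\ge7$ and a period. In the Fr\'echet space of smooth real time-periodic potentials that vanish for $|x|\ge1$, the conclusions of Theorem \ref{main} hold for all $V$ in a dense $G_\delta$ set. As before, they hold for every $H^1$ solution if $p=7$, and for every bounded one if $p>7$.
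\end{thm}

Both theorems follow from a rigidity statement. It concerns the equation
\begin{equation}\label{NLSl}
i\partial_tU=-\partial_x^2U+VU+\lambda G(U),\qquad G(U)=|U|^{p-1}U,\qquad\lambda\in\{0,1\}.
\end{equation}
We call a distributional solution on $\R^2$ \emph{nonradiative} if
\begin{equation}\label{W}
\iint\jb{t}^{-5/4}\Big(\jb{x}^{3/4}|U_x|^2+\one_{|x|\le2}|U|^2\Big)\,dx\,dt<\infty .
\end{equation}
A free wave violates \eqref{W}. Standing waves and exponentially localized Floquet states satisfy it. So do zero-energy resonances, which tend to constants at infinity.

\begin{thm}\label{liou}
Let $p\ge7$ be odd, let $V\in\cV$ have a break, and let $U$ be a nonradiative solution of \eqref{NLSl}. If $\lambda=1$, assume that $U\in C(\R;H^1)$ and that $|U|^{p-7}$ is bounded. Then $U=0$.
\end{thm}

\begin{rmk}
A jump in time is not enough by itself; the product form in the definition matters. Take an even positive standing wave $e^{i\omega t}Q$ and a small odd $b\in C_c^\infty(-1,1)$. Take also a periodic, piecewise analytic $\sigma\in C^1$ whose second derivative jumps. Set
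\[
\rho=Q^2+b'(x)\sigma(t),\qquad\theta=\omega t-\sigma'(t)\int_{-\infty}^x\frac{b}{2\rho}.
\]
Then $\sqrt\rho\,e^{i\theta}$ is a bound state for $V=(\sqrt\rho)_{xx}/\sqrt\rho-\theta_t-\theta_x^2-\rho^{(p-1)/2}$. This potential belongs to $\cV$, is piecewise analytic in $t$, and has jumps.
\end{rmk}

\begin{rmk}
We do not prove soliton resolution for a static potential, and we do not treat a given analytic forcing such as $\cos t$. The proof needs $G$ to be a polynomial, which is why $p$ is odd. For $p>7$ we do not know whether every solution is bounded.
\end{rmk}

\subsection{Difficulties and a sketch of the proof}

We aim for the inequality
\begin{equation}\label{LED}
\cA:=\int_0^T\!\!\int_{|x|\le2}|u|^2\,dx\,dt\ \le\ C\cB,\qquad\cB:=\sup_{[0,T]}\|u\|_{L^2}\|u_x\|_{L^2},
\end{equation}
with $C$ independent of $T$. The energy grows by at most a multiple of $\cA+\cB$, while $\cB$ is only of the order of its square root. So \eqref{LED} bounds the energy, and scattering follows.

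We prove \eqref{LED} by contradiction, in the spirit of \cite{Bu}. As in \cite{SS}, the basic tools are Morawetz estimates localized away from the potential. We supplement them with a convexity argument that bounds their error terms by $\cA$ and $\cB$ alone. If $\cA/\cB\to\infty$, we can then extract a nonzero nonradiative solution. It solves the nonlinear or the linear equation, according to the size of $u$ near the origin. This dichotomy accounts for the whole weakly localized part, including mass that spreads slowly.

The difficulty in Theorem \ref{liou} is that a smooth switch emits very little: less than any power of the frequency. We therefore work in a Gevrey class. We show that on each side of the break
\[
|\partial_t^nU|\le C^{n+1}(2n)!\,.
\]
This is exactly the regularity at which the Schr\"odinger equation can be solved as a power series in time with $x$ as the evolution variable. The two one-sided Taylor series agree to the left of the support of $\beta$. Continuing them into the support gives
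\[
|\beta(x)|\le\frac{C}{x-x_0}\int_{x_0}^x|\beta|
\]
near its left endpoint $x_0$. No smooth function can begin in this way. This last step is related to the Bukhgeim--Klibanov method for inverse problems \cite{BK}, and to the principle that corners always scatter \cite{BPS}.

\section{Preliminaries}

\subsection{Definitions}
We write $D_t=-i\partial_t$, $D_x=-i\partial_x$ and $\|\cdot\|_q=\|\cdot\|_{L^q(\R)}$. For a solution of \eqref{NLS} we set
\[
\rho=|u|^2,\qquad j=2\operatorname{Im}(\bar uu_x),\qquad S=4|u_x|^2+2\tfrac{p-1}{p+1}|u|^{p+1}.
\]
These satisfy
\begin{equation}\label{cons}
\rho_t+j_x=0,\qquad j_t+(S-\rho_{xx})_x=-2V_x\rho .
\end{equation}
For $V\in\cV$ the equation is globally well posed in $H^1$ and conserves mass \cite{Ca}. The energy
\[
\int|u_x|^2+V\rho+\tfrac2{p+1}|u|^{p+1}
\]
has derivative $\int V_t\rho$, except at the exceptional times of $V$, where it jumps by the integral of $\rho$ against the jump of $V$. In particular,
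\begin{equation}\label{Ngrow}
N(t):=\Big(1+\int|u_x|^2+|u|^{p+1}\Big)^{1/2}\quad\text{obeys}\quad N(t+s)\lesssim N(t)+|s|^{1/2}.
\end{equation}
Identities derived from \eqref{cons} hold for $H^1$ solutions by the usual regularization. Implicit constants may depend on $p$, on the mass, and on the potential.

\subsection{Dispersive estimates}
We use the dual local smoothing estimate \cite{KPV}
\begin{equation}\label{smooth}
\Big\||D_x|^{1/2}\int e^{-is\Delta}F(s)\,ds\Big\|_2\lesssim\|F\|_{L^1_xL^2_t}.
\end{equation}
Let $\Pi^\pm=\chi(\pm D_x/\kappa)$, where $\chi$ is smooth, vanishes on $(-\infty,1]$, and equals $1$ on $[2,\infty)$.

\begin{lemma}\label{prop}
For $r,\kappa>0$ and $s\ge0$,
\[
\|\one_{x\le r/2+\kappa s}\,e^{\pm is\Delta}\Pi^\pm\,\one_{x\ge r}\|_{L^2\to L^2}\lesssim\big(\kappa(r+\kappa s)\big)^{-10}.
\]
\end{lemma}
\begin{proof}
Scale to $\kappa=1$ and consider the upper sign. The kernel is evaluated at $z=x-y\le s-r/2$, where the derivative of the phase satisfies $2s\xi-z\ge s\xi+(s-z)$. On $\xi\sim2^k$, integration by parts and Schur's test give the bound $(2^k(2^ks+r))^{-10}$. Now sum over $k\ge0$.
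\end{proof}

Take a dyadic partition $1=P_0+\sum_{\mu=2,4,\dots}(P_\mu^++P_\mu^-)$ in the \emph{time} frequency $\tau$, with $P_\mu^\pm$ supported where $\mu/2\le\pm\tau\le2\mu$. For $z\ge0$, as operators on $L^\infty(\R_t)$,
\begin{equation}\label{mult}
\Big\|P_\mu^-\frac{\sin(z\sqrt{-D_t})}{\sqrt{-D_t}}\Big\|\lesssim\mu^{-1/4}\jb z^{1/2},\qquad
\Big\|P_\mu^+\frac{e^{-z\sqrt{D_t}}}{\sqrt{D_t}}\Big\|\lesssim\mu^{-1/2}e^{-z\sqrt\mu/2}.
\end{equation}
Both bounds follow by rescaling $\tau$ and using $\|\check m\|_1\lesssim\|m\|_2^{1/2}\|m'\|_2^{1/2}$.

\subsection{Gevrey series}
A \emph{Gevrey bound} is a bound $C^{n+1}(2n)!$ for the $n$th time derivative. Such bounds are preserved under products, because
\begin{equation}\label{binom}
\binom nk\frac{(2k)!\,(2n-2k)!}{(2n)!}\le\binom nk^{-1},\qquad\sum_{k=0}^n\binom nk^{-1}\le3 .
\end{equation}
Fix $K\ge1$. For a formal series $g=\sum g_n(x)t^n/n!$ with continuous coefficients on $[0,1]$, write $g\prec\phi$ if $|g_n(x)|\le\phi(x)K^n(2n)!$ for all $n$.

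\begin{lemma}\label{side}
Suppose that $w$ has $C^2$ coefficients and satisfies, as a formal series,
\[
w_{xx}=-iw_t+b_1w+b_2\bar w+f,\qquad w=w_x=0\ \text{ at }x=0 .
\]
Suppose also that $w,b_1,b_2\prec K$ and $f\prec\phi$. Then
\[
|w_n(x)|\le C(n,K)\int_0^x\phi\qquad\text{for }0\le x\le x_K:=(14K)^{-1/2}.
\]
\end{lemma}
\begin{proof}
Write $g\prec_l\phi$ if $|g_n|\le\phi K^{n+l}(2n+2l)!$ for all $n$. Let
\[
\mathcal Lg=-ig_t+b_1g+b_2\bar g,\qquad\mathcal Ig(x)=\int_0^x(x-y)g(y)\,dy .
\]
By \eqref{binom} and $\binom{2n+2l}{2k}\ge\binom{2n}{2k}$, the relation $g\prec_l\phi$ implies $\mathcal Lg\prec_{l+1}7\phi$. It also implies $\mathcal Ig\prec_l\mathcal I\phi$. Iterating $w=\mathcal If+\mathcal{IL}w$ a total of $m$ times gives
\[
|w_n(x)|\le K^n\sum_{l<m}(7K)^l\frac{(2n+2l)!}{(2l+1)!}x^{2l+1}\int_0^x\phi+K^{n+1}(7Kx^2)^m\frac{(2n+2m)!}{(2m)!}.
\]
Since $7Kx^2\le1/2$, we may let $m\to\infty$.
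\end{proof}

\section{Propagation estimates}

\subsection{Basic estimates}
Let $a(x,t)$ be a bounded weight and put $m=\int_{-\infty}^x\rho$. From \eqref{cons},
\begin{equation}\label{mor}
\frac{d}{dt}\int aj=\int a_xS+a_tj-a_{xxx}\rho-2aV_x\rho .
\end{equation}
Using also $m_t=-j$ and $4\rho|u_x|^2=\rho_x^2+j^2$, we obtain
\begin{equation}\label{imor}
\begin{split}
\frac{d}{dt}\int amj=\int&2a\rho_x^2+2\tfrac{p-1}{p+1}a|u|^{p+3}+a_xmS\\
&+a_tmj-2a_{xx}\rho^2-a_{xxx}m\rho-2amV_x\rho .
\end{split}
\end{equation}
For $a=1$ this is the interaction Morawetz identity of \cite{PV,CGT}. Take $a=1$ in \eqref{imor} and use $\|\rho\|_\infty^3\lesssim\|\rho\|_1\|\rho_x\|_2^2$. With $\cA$ and $\cB$ as in \eqref{LED}, this gives
\begin{equation}\label{L6}
\int_0^T\|u\|_\infty^6\,dt\lesssim\cA+\cB .
\end{equation}

\subsection{An exterior Morawetz estimate}

\begin{lemma}\label{ext}
For any $H^1$ solution of \eqref{NLS} on $[0,T]$ and any $R\ge4$,
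\[
\int_0^T\!\!\int_{|x|\le4}S\lesssim\cA+\cB,\qquad\int_0^T\!\!\int_{R\le|x|\le2R}S\lesssim R^{-1}\cA+R\cB .
\]
\end{lemma}
\begin{proof}
Let $\cH(x)=\int_0^T\rho\,dt$ and $\sigma(x)=\int_0^TS\,dt$. For $x>1$, integrating \eqref{cons} gives
\[
\sigma-\cH''=\int_x^\infty\big(j(T)-j(0)\big),\qquad\text{so}\qquad\cH''\ge\sigma-4\cB .
\]
In particular $\cH\in C^1$ there. The Cauchy--Schwarz inequality gives $(\cH')^2\le\cH\sigma$. Hence $\Phi=(\cH')^2-8\cB\cH$ satisfies
\[
\Phi'=2\cH'(\cH''-4\cB)\ge2\cH'\Phi/\cH\qquad\text{wherever }\cH'>0 .
\]
If $\cH'>0$ and $\Phi>0$ at some $x_1>1$, then $\cH'\ge\Phi(x_1)^{1/2}$ on $[x_1,\infty)$. This is impossible, since $\cH\in L^1$. Therefore $\cH'\le(8\cB\cH)^{1/2}$ for $x>1$. We have $\cH\le\cA$ somewhere in $(1,2)$, and the same reasoning applies on the left. Thus
\[
\cH(x)\lesssim\cA+\cB x^2\qquad(|x|\ge2).
\]
Now apply \eqref{mor} with nondecreasing time-independent weights. For the first bound, take $a'=1$ on $[-4,4]$ with $a'$ supported in $[-8,8]$. For the second, take $a=b(x/R)$, where $b=0$ on $(-\infty,1/2]$, $b'=1$ on $[1,2]$, and $b'=0$ on $[4,\infty)$. The potential term vanishes, and
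\[
\frac1R\int_0^T\!\!\int_R^{2R}S\lesssim\cB+R^{-3}\int_{R/2}^{4R}\cH\lesssim\cB+R^{-2}\cA .\qedhere
\]
\end{proof}

\subsection{An exterior interaction Morawetz estimate}
The next estimate adapts the exterior estimate of \cite{SS}. Here the excluded region expands in both time directions from an arbitrary time $t_0$. Note first that \eqref{W} implies
\begin{equation}\label{liminf}
\liminf_{t\to\pm\infty}\|U_x(t)\|_{L^2(|x|\ge|t|^{1/2}/4)}=0,
\end{equation}
because $|t|^{-5/4+3/8}$ is not integrable at infinity.

\begin{lemma}\label{tent}
Let $U\in C(\R;H^1)$ be a nonradiative solution of \eqref{NLS}. For $R\ge2$ and $t_0\in\R$, put $L(t)=(R^2+|t-t_0|)^{1/2}$. Then
\[
\int_\R\|U(t)\|_{L^\infty(|x|\ge L(t))}^6\,dt\lesssim R^{-1}.
\]
\end{lemma}
\begin{proof}
By reflection it suffices to treat $x>0$. Let $\zeta=\zeta_0(x/L)$, where $\zeta_0$ increases smoothly from $0$ to $1$ on $[1/2,1]$. Use $a=\zeta^4$ in \eqref{imor}. The potential term vanishes. Since $|a_t|\le|L'|a_x$ and $|L'|=1/(2L)$,
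\[
|a_tmj|\le a_xm\big(|U_x|^2+L^{-2}\rho\big).
\]
With $g=\zeta^2\rho$ we have $\int|a_{xx}|\rho^2\lesssim L^{-2}\|g\|_\infty$, and
\[
\|g\|_\infty^3\lesssim\|g\|_1\|g_x\|_2^2\lesssim\int a\rho_x^2+L^{-2}\|g\|_\infty .
\]
Young's inequality now gives
\[
\frac d{dt}\int amj\ge c\|g\|_\infty^3-CL^{-3}.
\]
We have $\int_\R L^{-3}dt=4/R$. By \eqref{liminf}, $\int amj$ tends to zero along sequences $t\to\pm\infty$.
\end{proof}

\section{Bounds for nonradiative states}

Throughout this section and the next, $V$ and $U$ satisfy the hypotheses of Theorem \ref{liou}, and the break is at $t=0$. We write $\cG=VU+\lambda G(U)$.

\subsection{Uniform decay}

\begin{lemma}\label{dec}
If $\lambda=1$, then $\sup_t\|U(t)\|_{H^1}<\infty$ and $|U(x,t)|\lesssim\jb x^{-3/8}$.
\end{lemma}
\begin{proof}
We use the incoming/outgoing decomposition of \cite{En,T04}. The derivative $w=U_x$ solves $iw_t+w_{xx}=\cG_x$. By hypothesis $|U|^{p-1}\lesssim|U|^6$. Hence $|\cG_x|\lesssim|U|^6|w|$ for $|x|\ge1$, and $\|\cG_x\|_2\lesssim N^4$, with $N$ as in \eqref{Ngrow}.

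Let $r\ge16$ and $0<\kappa\le1$. Let $\phi$ be a unit vector in $L^2$ supported in $x\ge r$. The part of $\phi$ with frequencies $|\xi|\le2\kappa$ contributes $O(\kappa)$ to $\langle w(t_0),\phi\rangle$. For the remaining parts $\Pi^\pm\phi$, consider
\[
\langle w(t_0\pm s),e^{\pm is\Delta}\Pi^\pm\phi\rangle .
\]
By Lemma \ref{prop}, \eqref{Ngrow} and \eqref{liminf}, this tends to zero along a sequence $s\to\infty$. Integrating its derivative in $s$, and arguing in the same way on the left, we obtain
\begin{equation}\label{enss}
\begin{split}
\|w(t_0)\|_{L^2(|x|\ge r)}\lesssim\kappa&+\int_\R\|U(t_0+s)\|^6_{L^\infty(|x|\ge r/2+\kappa|s|)}N(t_0+s)\,ds\\
&+\int_\R\big(\kappa(r+\kappa|s|)\big)^{-10}N(t_0+s)^4\,ds .
\end{split}
\end{equation}
If $\kappa r\ge1$, then $r/2+\kappa|s|\ge(r^2/16+|s|)^{1/2}$. So Lemma \ref{tent} gives
\begin{equation}\label{cone}
\int_\R\|U(t_0+s)\|^6_{L^\infty(|x|\ge r/2+\kappa|s|)}\,ds\lesssim r^{-1}.
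\end{equation}

We first bound the energy. Let $N_0=N(t_0)$, and take $\kappa=1$ and $r=16N_0^{1/2}$. For $\sigma\ge16$, Lemma \ref{tent} with $R=\sigma/2$ bounds the part of \eqref{cone} where $\sigma\le|s|\le2\sigma$ by $C/\sigma$. Together with \eqref{Ngrow}, this turns \eqref{enss} into
\[
\|w(t_0)\|_{L^2(|x|\ge r)}\lesssim1+r^{-1}N_0+r^{-9}N_0^4\lesssim N_0^{1/2}.
\]
The same bound holds for $t\in[t_0,t_0+1]$, where $N(t)\sim N_0$. For these times,
\[
\int_{|x|\ge r}|U|^{p+1}\lesssim\|U\|_{L^\infty(|x|\ge r)}^6\lesssim\|w\|^3_{L^2(|x|\ge r)}\lesssim N_0^{3/2}.
\]
Next apply \eqref{mor} on $[t_0,t_0+1]$ with a bounded nondecreasing weight $b(x/r)$, where $b'=1$ on $[-1,1]$. This gives
\[
\int_{t_0}^{t_0+1}\!\!\int_{|x|\le r}S\lesssim rN_0\lesssim N_0^{3/2}.
\]
Adding these bounds yields $N_0^2\lesssim N_0^{3/2}$. So $N$ is bounded.

Now take $\kappa=r^{-3/4}$. The last integral in \eqref{enss} is $O(\kappa^{-2}(\kappa r)^{-9})=O(r^{-3/4})$. By \eqref{cone},
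\[
\|U_x(t_0)\|_{L^2(|x|\ge r)}\lesssim r^{-3/4}.
\]
Finally, $|U(x)|^2\le2\|U\|_2\|U_x\|_{L^2(|y|\ge|x|)}$.
\end{proof}

\subsection{Regularity in the exterior}
We read \eqref{NLSl} as the equation $U_{xx}=D_tU+\cG$ in the variable $x$. It is elliptic for positive time frequencies and oscillatory for negative ones.

\begin{lemma}\label{rep}
For $x\ge1$,
\begin{align*}
P_\mu^+U(x)&=-\int_\R\frac{e^{-|x-y|\sqrt{D_t}}}{2\sqrt{D_t}}P_\mu^+\cG(y)\,dy,\\
P_\mu^-U(x)&=\int_x^\infty\frac{\sin((y-x)\sqrt{-D_t})}{\sqrt{-D_t}}P_\mu^-\cG(y)\,dy .
\end{align*}
\end{lemma}
\begin{proof}
If $\lambda=1$, the integrals converge by \eqref{mult} and Lemma \ref{dec}. If $\lambda=0$, then $\cG$ is supported in $|y|\le1$ and $\jb t^{-5/8}\cG\in L^2$. In the first formula, the difference of the two sides is a tempered solution of the free equation with time frequencies $\tau\ge1$. Since $\xi^2+\tau\neq0$ there, it vanishes.

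For the second formula, apply variation of constants to $\chi(y/r)P_\mu^-U$, where $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. It suffices to show that the terms with derivatives of $\chi$ vanish as $r\to\infty$. Let $k(z,s)$ be the time kernel of the first operator in \eqref{mult}. By Plancherel's theorem and interpolation,
\[
\|\jb s^{5/8}k(z,s)\|_{L^2_s}\lesssim_\mu\jb z^{5/8}.
\]
By \eqref{W}, in $L^2(\{r\le y\le2r\}\times\R)$ we have
\[
\|\jb s^{-5/8}U_y\|\lesssim r^{-3/8},\qquad\|\jb s^{-5/8}U\|\lesssim r^{5/8}.
\]
The second bound follows by integrating $U_y$ from $[1,2]$. At a fixed point $(x,t)$, the terms in question are therefore bounded by
\[
Cr^{5/8+1/2}\big(r^{-1-3/8}+r^{-2+5/8}\big)\lesssim r^{-1/4}.\qedhere
\]
\end{proof}

\begin{lemma}\label{extgev}
There is $R_0\ge2$ such that $U$ is smooth for $|x|\ge R_0$. On compact subsets of this region, $U$, $U_x$ and $U_{xx}$ obey Gevrey bounds.
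\end{lemma}
\begin{proof}
It is enough to bound $\partial_t^nU$ for $x\ge R_0$. The spatial derivatives are then controlled by the equation and \eqref{binom}.

Suppose first that $\lambda=0$ and $x\ge2$. By Lemma \ref{rep}, $P_\mu^-U=0$. Estimating the kernel of the first formula in $L^2(\jb s^2ds)$ gives, locally in $t$,
\[
|\partial_t^nP_\mu^+U|\le C^{n+1}\mu^{n+1}e^{-\sqrt\mu/2}.
\]
Also $|\partial_t^nP_0U|\le C^{n+1}$ locally. The sum over $\mu$ is a Gevrey bound.

Now let $\lambda=1$. Following an idea of Hale and Raugel \cite{HR}, we recover the high frequencies from the low ones by a contraction. Let $\Box_m=\varphi(D_t-m)$, $m\in\mathbb Z$, be a partition of unity with $\varphi\in C_c^\infty(-1,1)$ even. For a function of time and $0\le\alpha\le1$, put
\[
\|f\|_{(\alpha)}=\sum_me^{\alpha\sqrt{|m|}}\|\Box_mf\|_\infty .
\]
This norm dominates $\|f\|_\infty$ and is invariant under conjugation. The square root is subadditive, so $\|fg\|_{(\alpha)}\lesssim\|f\|_{(\alpha)}\|g\|_{(\alpha)}$, uniformly in $\alpha$. For large $R$, let $\alpha(x)=\frac18\min(x-R,1)$ and define
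\[
\|h\|_X=\sup_{x\ge R}x^{3/8}\|h(x)\|_{(\alpha(x))},\qquad\|h\|_Y=\sup_{x\ge R}x^{3/8}\|h(x)\|_\infty .
\]
By Lemma \ref{dec}, $\|P_0U\|_X+\|U\|_Y\lesssim1$, uniformly in $R$.

Sum the formulas of Lemma \ref{rep} over $\mu$, and call the resulting operator-valued kernel $\mathcal K(x,y)$. Then $h=U-P_0U$ satisfies, for $x\ge R$,
\begin{equation}\label{fix}
h(x)=h_0(x)+\int_R^\infty\mathcal K(x,y)\,G(P_0U+h)(y)\,dy,
\end{equation}
where $h_0(x)=\int_{-\infty}^R\mathcal K(x,y)\cG(y)\,dy$. By \eqref{mult}, the oscillatory part of $\mathcal K$ has norm $O(\jb{x-y}^{1/2})$ on $L^\infty_t$. It vanishes unless $y>x$, and in that case $\alpha(y)\ge\alpha(x)$. The elliptic part has norm $O(e^{-|x-y|/4})$ on $L^\infty_t$. On the range of $\Box_m$ it has norm
\[
O\big(|m|^{-1/2}e^{-|x-y|\sqrt m/4}\big)\quad\text{if }m\ge1,
\]
and it vanishes if $m\le0$. Since $\alpha$ has Lipschitz constant $1/8$, we conclude that
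\[
\|\mathcal K(x,y)f\|_{(\alpha(x))}\lesssim\big(\one_{y>x}\jb{x-y}^{1/2}+e^{-|x-y|/8}\big)\|f\|_{(\alpha(y))}.
\]
The same estimate holds in $L^\infty_t$. Now $G$ is a polynomial in $U,\bar U$ of degree $p\ge7$. So on a ball of fixed radius in either $X$ or $Y$, the integral in \eqref{fix} has size and Lipschitz constant at most
\[
C\sup_{x\ge R}x^{3/8}\int_R^\infty\big(\one_{y>x}\jb{x-y}^{1/2}+e^{-|x-y|/8}\big)y^{-21/8}\,dy\lesssim R^{-3/4}.
\]

Only the elliptic part contributes to $h_0$. Since $U\in L^\infty H^1$ and $U_t\in L^\infty H^{-1}$, the solution is uniformly $C^{1/4}$ in time. Hence $\|\Box_m\cG(y)\|_\infty\lesssim|m|^{-1/4}y^{-9/4}$ for $y\ge1$ and $m\geq 1$. Splitting the integral at $y=R/2$ gives
\[
\|h_0(x)\|_{(\alpha(x))}\lesssim R^{-9/4}e^{-(x-R)/8}\sum_{m\ge1}m^{-5/4}+e^{-x/16}.
\]
Thus $\|h_0\|_X\lesssim1$.

For large $R$, the right side of \eqref{fix} is therefore a contraction on the balls of one fixed large radius in $X$ and in $Y$. The first ball lies inside the second, and the second contains $h$. By uniqueness, $h\in X$. So
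\[
\|\Box_mU(x)\|_\infty\lesssim e^{-\sqrt{|m|}/8}\qquad\text{for }x\ge R_0:=R+1 .
\]
Bernstein's inequality converts this into a Gevrey bound.
\end{proof}

\subsection{Regularity up to the break}

\begin{lemma}\label{intgev}
For some $\delta>0$, the solution is smooth on each of the closed strips $\R\times[0,2\delta]$ and $\R\times[-2\delta,0]$. On each strip it obeys Gevrey bounds, locally uniformly in $x$.
\end{lemma}
\begin{proof}
We treat $J=[0,2\delta]$, on which $V=V^+$. Choose $\chi,\tilde\chi\in C_c^\infty$ with $\chi=1$ on $[-R_0-1,R_0+1]$ and $\tilde\chi=1$ on the support of $\chi$. Then $v=\chi U$ solves
\[
iv_t+v_{xx}=F:=\chi\cG+2\chi'U_x+\chi''U .
\]
For $t\in J$, choose $t'=t\pm\delta\in J$. Duhamel's formula reads
\begin{equation}\label{duh}
v(t)=\tilde\chi\,e^{i(t-t')\Delta}v(t')-i\tilde\chi\int_{t'}^te^{i(t-s)\Delta}F(s)\,ds .
\end{equation}
The kernel of $e^{\pm i\delta\Delta}$ is smooth and $v(t')$ has compact support. So the first term is bounded in every $H^k$ by $C_{\delta,k}\|v(t')\|_{H^{-1}}$. By \eqref{smooth}, the second term is half a derivative smoother than $F$. Initially $F\in L^2(J;H^1)$, and $U$ is smooth wherever $\chi\ne1$. By induction, $v\in L^\infty(J;H^k)$ for all $k$. The equation then gives smoothness in time on $J$.

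Let $I$ be a compact interval containing the support of $\tilde\chi$, and put
\[
Y_n=\sup_{t\in J}\|\partial_t^nU(t)\|_{H^1(I)}.
\]
We claim that $Y_n\le A^{n-1/2}(2n)!$ for all $n\ge1$, if $\delta$ is small and $A$ is large. Suppose that this holds below order $n$, and expand $\partial_t^nF$ by the Leibniz rule. The terms that contain $\partial_t^nU$, or its conjugate, inside $\chi\cG$ are bounded by $C_0Y_n$. The constant $C_0$ is independent of $n$, $A$ and $\delta$. Every other term in $\chi\cG$ either has all derivatives on $V^+$, or has at least two differentiated factors. By \eqref{binom}, Lemma \ref{extgev}, the analyticity of $V^+$, and the algebra property of $H^1(I)$,
\[
\|\partial_t^nF\|_{H^1}\le C_0Y_n+C(C^n+A^{n-1})(2n)!\,.
\]
In the same way, the equation gives
\[
\|\partial_t^nv\|_{H^{-1}}\le\|\partial_t^{n-1}v\|_{H^1}+\|\partial_t^{n-1}F\|_{H^1}\le C(C^n+A^{n-1})(2n)!\,.
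\]
Apply \eqref{duh} to $\partial_t^nv$, and use Lemma \ref{extgev} for $(1-\chi)U$. We obtain
\[
Y_n\le C_1\delta Y_n+C_\delta(C^n+A^{n-1})(2n)!\,,
\]
with $C_1$ independent of $\delta$. Choose $\delta$ so that $C_1\delta\le1/2$. Then choose $A$ so that $2C_\delta(C^n+A^{n-1})\le A^{n-1/2}$ for every $n\ge1$. This closes the induction.
\end{proof}

\section{Rigidity at a break: proof of Theorem \ref{liou}}

Let
\[
u^\pm=\sum_nu_n^\pm(x)\frac{t^n}{n!},\qquad u_n^\pm=\partial_t^nU(\cdot,0^\pm),
\]
be the one-sided Taylor series of $U$ at the break. Their coefficients are smooth and obey Gevrey bounds, by Lemma \ref{intgev}. Both have the constant term $\psi=U(\cdot,0)$, and they satisfy
\begin{equation}\label{rec}
iu_{n+1}^\pm=-(u_n^\pm)''+\big(V^\pm u^\pm+\lambda G(u^\pm)\big)_n .
\end{equation}
If $\psi=0$, then $U=0$ by uniqueness for the Cauchy problem. Indeed, for $\lambda=0$ Duhamel's formula first places $U$ in $C(\R;L^2)$, and mass is then conserved. Assume from now on that $\psi\not\equiv0$.

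\subsection{Finite order of vanishing}
Suppose that $\psi$ vanishes to infinite order at a point. By \eqref{rec}, so does every $u_n^-$. Apply Lemma \ref{side} on both sides of that point, with
\[
w=u^-,\qquad b_1=V^-+\lambda|u^-|^{p-1},\qquad b_2=f=0 .
\]
It shows that $\psi=0$ nearby. So the set of zeros of infinite order is both open and closed. Since $\psi\not\equiv0$, this set is empty.

\subsection{The edge of the support}
Translate in $x$ so that $0=\min\operatorname{supp}\beta$. Since $\beta$ is smooth, it vanishes to infinite order at $0$. Let $\nu\ge0$ be the order of vanishing of $\psi$ at $x=0$. Let $k\ge0$ be the order of vanishing of the analytic function $\eta$ at $t=0$.

The difference $w=u^+-u^-$ satisfies
\begin{equation}\label{diff}
w_{xx}=-iw_t+b_1w+b_2\bar w+\beta g,\qquad g=\eta u^+ .
\end{equation}
Here $b_1$ and $b_2$ are polynomials in $V^-$, $u^\pm$ and $\bar u^\pm$, so they obey Gevrey bounds. Since $w_0=0$, reading \eqref{diff} as a recursion in $n$ gives two facts. First, every $w_n$ vanishes for $x\le0$. Second, $w_0=\dots=w_k=0$ and
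\begin{equation}\label{first}
iw_{k+1}=\eta^{(k)}(0)\,\beta\psi .
\end{equation}

By \eqref{rec}, $u_n^+$ vanishes at $0$ to order at least $\nu-2n$. Hence $g_n$ vanishes there to order at least $\nu+2k-2n$. For a sufficiently large $K$, it follows that
\[
|g_n(x)|\le K^{n+1}(2n)!\,\epsilon^{\nu+2k-2n}\qquad(0\le x\le\epsilon\le1,\ n\ge0).
\]
Indeed, for $2n\ge\nu+2k$ this is weaker than the Gevrey bound. For the finitely many remaining $n$ it is Taylor's theorem. Enlarge $K$ so that $w,b_1,b_2\prec K$.

Now rescale. The series $\tilde w(x,t)=w(\epsilon x,\epsilon^2t)$ satisfies the hypotheses of Lemma \ref{side}, with the same $K$ and with
\[
\phi(x)=K\epsilon^{\nu+2k+2}|\beta(\epsilon x)| .
\]
Its coefficient of order $k+1$ is $\epsilon^{2k+2}w_{k+1}(\epsilon x)$. Evaluate the conclusion of the lemma at $x_K$, and write $x=\epsilon x_K$. We obtain
\[
|w_{k+1}(x)|\le Cx^{\nu-1}\int_0^x|\beta|\qquad(0<x\le x_K).
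\]
For small $x>0$ we have $|\psi(x)|\ge cx^\nu$. So \eqref{first} gives
\[
|\beta(x)|\le\frac{C_*}{x}\int_0^x|\beta| .
\]
This says that $x^{-C_*}\int_0^x|\beta|$ is nonincreasing near $0$. It tends to zero as $x\downarrow0$, because $\beta$ vanishes to infinite order. Hence $\beta=0$ near $0$, which contradicts the choice of the origin. This proves Theorem \ref{liou}. \qed

\section{Proof of Theorems \ref{main} and \ref{generic}}

\subsection{Local energy decay}

\begin{prop}\label{led}
Let $V$ be as in Theorem \ref{main}, and let $M,\Lambda\ge1$. There are $\epsilon,C>0$ with the following property. Suppose that $\tilde V\in\cV$ and $\|\tilde V-V\|_{L^\infty_tC^1_x}<\epsilon$. Let $u$ be an $H^1$ solution of \eqref{NLS} on $[0,T]$ with potential $\tilde V$, such that $\|u\|_2^2\le M$ and $|u|^{p-7}\le\Lambda$. Then $\cA\le C\cB$.
\end{prop}
\begin{proof}
Suppose not. Then there are potentials $V_n\to V$ in $L^\infty_tC^1_x$, and solutions $u_n$ on $[0,T_n]$, for which $R_n:=(\cA_n/\cB_n)^{1/2}\to\infty$. Define
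\[
e_n(t)=\int_{|x|\le2}\rho_n+\int_{|x|\le R_n}\jb x^{3/4}S_n+\|u_n\|_\infty^6
\]
on $[0,T_n]$, and set $e_n=0$ elsewhere. Sum Lemma \ref{ext} over dyadic $R\le R_n$ and add \eqref{L6}. This gives
\[
\int e_n\,dt\lesssim\cA_n+R_n^{7/4}\cB_n\lesssim\cA_n .
\]

We now select a time. Let $q_n(s)=\int_s^{s+1}\int_{|x|\le2}\rho_n$. Since $\rho_n\le\cB_n$ pointwise, for large $n$ we have $T_n\ge R_n^2/4$ and
\[
\int_{R_n}^{T_n-R_n}q_n(s)\,ds\ge\cA_n-CR_n\cB_n\ge\cA_n/2 .
\]
On the other hand, $\iint\jb{t-s}^{-5/4}e_n(t)\,dt\,ds\lesssim\cA_n$. So there is $s_n\in[R_n,T_n-R_n]$ such that
\begin{equation}\label{sel}
\delta_n^2:=q_n(s_n)>0,\qquad\int\jb{t-s_n}^{-5/4}e_n(t)\,dt\lesssim\delta_n^2 .
\end{equation}
Pass to a subsequence along which $\delta_n\to\delta\in[0,M^{1/2}]$, and along which $V_n(x,t+s_n)$ converges in $L^1_{\rm loc}$ to a limit $V_\infty$ of $V$. Put
\[
U_n(t)=\begin{cases}u_n(s_n+t)&\text{if }\delta>0,\\ \delta_n^{-1}u_n(s_n+t)&\text{if }\delta=0.\end{cases}
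\]
By \eqref{sel}, $U_n$ is locally bounded in $L^2_tH^1_x$. If $\delta>0$, it is also locally bounded in $L^{p+1}$. If $\delta=0$, the nonlinear term $\delta_n^{-1}G(u_n(s_n+\cdot))$ is locally $O(\delta_n^{(p-1)/(p+1)})$ in $L^{(p+1)/p}$. In both cases $\partial_tU_n$ is locally bounded in $L^1_tH^{-1}_x$. By the Aubin--Lions--Simon lemma \cite{Sim}, a subsequence converges in $L^2_{\rm loc}(\R^2)$ and almost everywhere. The limit $U$ solves \eqref{NLSl} with potential $V_\infty$, with $\lambda=1$ if $\delta>0$ and $\lambda=0$ if $\delta=0$. It is nonzero by the normalization. It satisfies \eqref{W} by \eqref{sel} and lower semicontinuity.

Suppose that $\delta>0$. Then $U\in L^\infty_tL^2_x$, and \eqref{sel} gives
\[
|U|^{p-1}\le\Lambda|U|^6\in L^1_{t,\rm loc}L^\infty_x .
\]
So $U\in C(\R;L^2)$, and Duhamel's formula holds. By \eqref{W}, $U(t_1)\in H^1$ for some $t_1$. Gronwall's inequality in $L^2$ shows that $U$ coincides with the global $H^1$ solution that has this datum. Thus $U\in C(\R;H^1)$.

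In either case, $V_\infty$ has a break and Theorem \ref{liou} gives $U=0$. This is a contradiction.
\end{proof}

\subsection{Bounded energy and scattering}
We show that Theorem \ref{main} follows from \eqref{LED}, for any potential in $\cV$. By Lemma \ref{ext} and \eqref{L6}, inequality \eqref{LED} implies
\begin{equation}\label{fin}
\int_0^T\Big(\|u\|_{H^1(-2,2)}^2+\|u\|_\infty^6\Big)dt\lesssim\cB\lesssim\sup_{[0,T]}\|u_x\|_2 .
\end{equation}
For $t\ge1$, the continuity equation gives
\[
\int_{|x|\le1}\rho(t)\lesssim\int_{t-1}^t\|u\|^2_{H^1(-2,2)}\,ds .
\]
The exceptional times of $V$ are uniformly separated. So the total change of the energy on $[0,T]$, including its jumps, is bounded by a constant plus a multiple of the left side of \eqref{fin}. Hence
\[
\sup_{[0,T]}\|u_x\|_2^2\lesssim1+\sup_{[0,T]}\|u_x\|_2,
\]
with constants that depend on $u(0)$ but not on $T$. This proves \eqref{bdd}, and then \eqref{fin} gives \eqref{decay}.

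It follows that $G(u)\in L^1_tH^1_x$. Also $Vu\in L^2_tH^1_x$ has compact support in $x$. By \eqref{smooth}, $e^{-it\Delta}u(t)$ converges in $\dot H^1$ to some $u_+$. The mass is bounded, so $u_+\in H^1$ and $\|u(t)\|_\infty\to0$.

It remains to prove convergence in $L^2$. Let $\chi$ be smooth, with $\chi=0$ for $x\le1$ and $\chi=1$ for $x\ge2$. Let $z$ be the odd extension of $\chi u$. Then
\[
iz_t+z_{xx}=F_1+F_2,
\]
where $F_1\in L^1_tL^2_x$, and $F_2\in L^2_{t,x}$ is odd and supported in $|x|\le2$. So $F_2$ is the derivative of a compactly supported function. By \eqref{smooth}, its Duhamel integral converges in $\dot H^{-1/2}\cap\dot H^{1/2}\subset L^2$. Thus $z=e^{it\Delta}z_++o_{L^2}(1)$ for some $z_+\in L^2$. The asymptotics of the free flow then give
\[
\one_{x>0}\,u(t)=e^{it\Delta}\one_{D_x>0}\,z_++o_{L^2}(1).
\]
The same argument applies on $x<0$. So $e^{-it\Delta}u(t)$ converges in $L^2$, necessarily to $u_+$. This proves \eqref{scat}, and with Proposition \ref{led} it completes the proof of Theorem \ref{main}. \qed

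\subsection{Generic periodic potentials}
Let $\mathcal P$ be the space in Theorem \ref{generic}, with period $T_0$. For a $T_0$-periodic $V\in\cV$ with a break, let $\epsilon(V,n)$ be the constant of Proposition \ref{led} for $M=\Lambda=n$. Let $\mathcal O_n$ be the set of $\tilde V\in\mathcal P$ such that
\[
\|\tilde V-V\|_{L^\infty_tC^1_x}<\epsilon(V,n)
\]
for at least one such $V$. This set is open.

It is also dense. Given an element of $\mathcal P$ and $k\ge1$, approximate it in $C^k$ by a Fej\'er sum $V_0$ in time. Fix $0\ne\beta\in C_c^\infty(-1,1)$, and for small $\sigma>0$ set
\[
V=V_0+\sigma\,|\sin(\pi t/T_0)|^{2k+1}\beta(x).
\]
This potential has a break at $t=0$ and is close to $V_0$ in $C^k$. Its mollifications in time belong to $\mathcal P$ and converge to it in $C^k$. So they eventually lie in $\mathcal O_n$.

By Baire's theorem, $\bigcap_n\mathcal O_n$ is a dense $G_\delta$ set. For a potential in this set, every solution considered in Theorem \ref{generic} satisfies \eqref{LED}. The previous subsection then applies. \qed

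\end{document}
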